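\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\g{\mathfrak{g}}
\def\R{\mathbb{R}}
\def\H{\mathbb{H}}
\def\Fill{\operatorname{Fill}}
\def\pr{\operatorname{pr}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }

\begin{document}

\title[The Ehrenpreis property in variable curvature]
{The Ehrenpreis property for manifolds of pinched negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given $n\ge3$ and $\epsilon>0$, we find $\eta>0$ with the following property. If $M$ is a closed Riemannian $n$-manifold with sectional curvature in $[-1-\eta,-1]$, then every closed hyperbolic surface has a finite cover which maps into $M$ so that the length of each closed geodesic changes by a factor of at most $1+\epsilon$. The number $\eta$ depends on neither the volume nor the injectivity radius of $M$, and $M$ need not carry a locally symmetric metric. In particular $\pi_1(M)$ contains a quasiconvex surface subgroup, which answers Gromov's question for these manifolds. We also show that such surfaces run close to every tangent plane, and that their fundamental classes span $H_2(M;\mathbb{Q})$.
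\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of negative curvature. For $\gamma\in\pi_1(M)$, let $\ell_M(\gamma)$ be the length of the closed geodesic in the free homotopy class of $\gamma$. We call $M$ {\it $\eta$-pinched} if its sectional curvatures lie in $[-1-\eta,-1]$.

Let $S$ be a closed oriented hyperbolic surface. A continuous map $F:S\to M$ has {\it distortion at most $K$} if
$$
K^{-1}\ell_S(\gamma)\le \ell_M(F_*\gamma)\le K\ell_S(\gamma)
\qquad\text{for all }\gamma\in\pi_1(S).
$$
Such a map is injective on the fundamental group. Our main result is the following.

\head{Theorem 1.} {\it For every $n\ge3$ and $\epsilon>0$ there exists $\eta=\eta(n,\epsilon)>0$ such that the following holds. If $S$ is any closed hyperbolic surface and $M$ is any closed $\eta$-pinched $n$-manifold, then there are a finite cover $S'\to S$ and a map $F:S'\to M$ of distortion at most $1+\epsilon$ for which $F_*\pi_1(S')$ is quasiconvex in $\pi_1(M)$.}

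\medskip

When $M$ is a second hyperbolic surface, this conclusion is the Ehrenpreis conjecture written in terms of lengths. Markovi\'c and \v Sari\'c \cite{MS} gave early evidence for the conjecture by constructing covers of the modular torus which are related by almost conformal maps that are not homotopic to conformal ones. Their construction uses the arithmeticity of $PSL_2(\mathbb{Z})$. Kahn and Markovi\'c \cite{KM2} proved the conjecture for closed surfaces, and Luo \cite{Luo} made it effective.

In higher dimensions, Kahn and Markovi\'c \cite{KM1} found nearly geodesic surfaces in every closed hyperbolic $3$-manifold. Their method was extended to other cocompact lattices by Hamenst\"adt \cite{Ham}, Kahn--Labourie--Mozes \cite{KLM} and Kahn--Rao \cite{KR}; see also \cite{Rao} and \cite{G2}. In all of these works the target is locally symmetric, and the method of \cite{KM1} rests on exponential mixing on a homogeneous space. The underlying problem, a case of Gromov's question on one-ended hyperbolic groups (see \cite{Be}), involves no such structure.

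\head{Problem.} {\it Does the fundamental group of every closed negatively curved manifold contain the fundamental group of a closed surface of genus at least two?}

\medskip

Theorem 1 gives a positive answer under an assumption on the curvature alone.

\head{Corollary 1.} {\it For every $n\ge3$ there exists $\eta_n>0$ such that the fundamental group of every closed $\eta_n$-pinched $n$-manifold contains a quasiconvex surface subgroup.}

\begin{proof} Take $\eta_n=\eta(n,1)$ and any surface $S$ in Theorem 1. \end{proof}

It is essential here that $\eta_n$ does not depend on the size of $M$. For every $n\ge4$ and $\eta>0$, Gromov and Thurston \cite{GT} constructed closed $\eta$-pinched $n$-manifolds with no hyperbolic metric, and Ontaneda \cite{On} constructed many more pinched manifolds. So Corollary 1 cannot be obtained by deforming the metric to a hyperbolic one. Those examples are assembled from hyperbolic pieces, in which some surfaces may be visible directly. Our proof uses no information on how $M$ is built, and it produces surfaces in all directions.

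\head{Theorem 2.} {\it The number $\eta$ in Theorem 1 can be chosen so that the following also holds for all $S$ and $M$.

{\rm (a)} Given a point $q$ of the universal cover $\widetilde M$ and a $2$-plane in $T_q\widetilde M$, one can choose $F$ so that the limit set of a conjugate of $F_*\pi_1(S')$, viewed in the unit sphere of $T_q\widetilde M$, is within Hausdorff distance $\epsilon$ of the unit circle of the plane.

{\rm (b)} The classes $F_*[S']$ of the maps in Theorem 1 span $H_2(M;\mathbb{Q})$.}

\medskip

For hyperbolic $3$-manifolds, the model for (b) is the theorem of Liu and Markovi\'c \cite{LM}.

\head{Remark.} Our constant $\eta_n$ is small and we do not compute it. We do not solve the Problem for arbitrary negative curvature.

\medskip

We outline the proof. Following Bowen's approach to free groups \cite{Bo}, we look for a finite set on which a surface group acts and which lies in the frame bundle of $M$ as an approximate orbit. Each generator gives a volume preserving map of the frame bundle, and we approximate it by a permutation, as in Lax \cite{Lax}. The surface relation then fails by a permutation of small displacement. We pass this defect to the next sheet of a cyclic cover of the surface. In that sheet we deform the handles, in different ways over different parts of the finite set, so that the incoming defect is cancelled. The outgoing defect has size $O(\eta)$, whatever the incoming one was. There are finitely many possible defects, so the process closes up.

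The cancellation has a homological obstruction. It is handled in Proposition 3.1, which takes the place of the good pants homology of \cite{KM2}. Every estimate which affects $\eta$ is local in the universal cover, and no mixing is used. The Ehrenpreis theorem of \cite{KM2} enters only at the end, to pass from one surface $S$ to all of them.

\section{The frame bundle}

Let $G=SO_0(n,1)$, let $\g=\mathfrak{so}(n)\oplus\R^n$ be its Lie algebra, and let $N=\dim\g$. Fix an $SO(n)$-invariant inner product on $\g$ which is standard on $\R^n$ and makes the two summands orthogonal. Let $B_r$ be the closed ball of radius $r$ in $\g$.

Let $M$ be closed and $\eta$-pinched, where $0<\eta\le1$. By passing to a double cover we may assume that $M$ is oriented. Put $\Gamma=\pi_1(M)$, and let $\pr:X\to\widetilde M$ be the bundle of oriented orthonormal frames. Each $\xi\in\g$ defines a vector field $\xi^*$ on $X$. An element of $\mathfrak{so}(n)$ rotates the frame. An element $v\in\R^n$ transports it along the geodesic whose velocity has coordinates $v$. If $\widetilde M=\H^n$, then $X=G$ and $\xi^*$ is the left invariant field.

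Give $X$ the metric for which $\xi\mapsto\xi^*(x)$ is an isometry at every $x$. Its volume $\mu$ is the Liouville measure, and all the fields $\xi^*$ are divergence free. The group $\Gamma$ acts freely on $X$ and preserves these objects, and $\Gamma\backslash X$ is compact and connected. Put
$$
Z(\xi,\zeta)=[\xi^*,\zeta^*]-[\xi,\zeta]^* .
$$
This field is divergence free. By the structure equations it vanishes if $\xi$ or $\zeta$ lies in $\mathfrak{so}(n)$. For $\xi,\zeta\in\R^n$ it is the vertical field given by the difference of the curvature tensors of $M$ and $\H^n$. The curvature tensor is recovered from the sectional curvature by polarization, so
\begin{equation}\label{Z}
|Z(\xi,\zeta)|=O(\eta|\xi||\zeta|).
\end{equation}

A {\it word} is a finite sequence $w=(\xi_1,\dots,\xi_k)$ in $\g$. Let $x\cdot w$ be the point reached from $x$ by flowing for unit time along $\xi_1^*$, then along $\xi_2^*$, and so on. The path so traced is the {\it trajectory} of $x$ under $w$. We write
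$$
\bar w=\exp\xi_1\cdots\exp\xi_k\in G,\qquad
\Sigma(w)=\xi_1+\dots+\xi_k,\qquad w^{-1}=(-\xi_k,\dots,-\xi_1).
$$

{\it Implied constants may depend on $n$ and on the words, or compact smooth families of words, under discussion. They never depend on $M$ or $\eta$.} The map $x\mapsto x\cdot w$ preserves $\mu$. It is $O(1)$-biLipschitz, since the brackets $[\xi^*,\zeta^*]$ are bounded.

\head{Lemma 2.1.} {\it Let $w_s$, $0\le s\le1$, be a smooth family of words with $k$ letters. The velocity field of the isotopy $x\mapsto x\cdot w_s$ is $(\bar w_s^{-1}\partial_s\bar w_s)^*+Y_s$, where $Y_s$ is an integral over $[0,k]$ of fields of the form $u_*Z(\xi,\zeta)$, with $u$ a bounded word and $\xi,\zeta$ bounded. In particular $|Y_s|=O(\eta)$.}

\begin{proof}
Let $\Phi_{s,t}(x)$ be the point at time $t$ on the trajectory of $x$ under $w_s$. Its velocity field in $t$ is $A^*$, where $A=A(s,t)$ is the current letter. Let $b$ be its velocity field in $s$. Equality of mixed partial derivatives gives
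$$\partial_tb+[A^*,b]=(\partial_sA)^*.$$
For $X=G$ the solution is left invariant. It is given by $B(s,t)\in\g$, where $\partial_tB+[A,B]=\partial_sA$, $B(s,0)=0$ and $B(s,k)=\bar w_s^{-1}\partial_s\bar w_s$. In general $Y=b-B^*$ vanishes at $t=0$ and satisfies $\partial_tY+[A^*,Y]=Z(B,A)$. Thus $Y$ at time $k$ is the integral over $t$ of $Z(B,A)$, pushed forward by the flow from time $t$ to time $k$.
\end{proof}

This computation shows that the maps $\xi\mapsto x\cdot\xi$ and $\xi\mapsto x\cdot(v,A)$, where $\xi=A+v\in\mathfrak{so}(n)\oplus\R^n$, both have differential $I+O(|\xi|)$ in our trivialization of $TX$. The second map is injective on a ball of definite size, by the Cartan--Hadamard theorem. So it is a chart there, and in this chart the first map has differential close to $I$. Hence there is $r_0=r_0(n)\in(0,1)$ such that $\xi\mapsto x\cdot\xi$ is $2$-biLipschitz on $B_{r_0}$ and its image contains the ball of radius $r_0/2$ about $x$.

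If $d(x,y)<r_0/2$ and $y=x\cdot\xi$ with $\xi\in B_{r_0}$, we write $\xi=\log_xy$. We denote by $[x,y]$ the arc $x\cdot(t\xi)$, $0\le t\le1$. Since $\log_yx=-\log_xy$, we have $[y,x]=-[x,y]$, and $\log_xy$ has bounded derivative in both variables.

\head{Definition 2.2.} For a $\Gamma$-invariant measure or current $T$ on $X$, the {\it local mass} $\|T\|$ is the supremum of its mass over the unit balls of $X$. For a $\Gamma$-invariant $1$-current $J$, put
$$\Fill(J)=\inf\{\|T\|:\ T\text{ is a $\Gamma$-invariant $2$-current and }\partial T=J\}.$$
We write $J\equiv J'$ if $\Fill(J-J')=O(\eta)$.

\medskip

We will repeatedly use the following {\it strip estimate}. Consider two parametrized curves of bounded length which are closed, or have the same endpoints, and which stay within $\kappa<r_0/2$ of each other. The arcs joining corresponding points sweep out a surface of area $O(\kappa)$ whose boundary is the difference of the curves. Now integrate over a $\Gamma$-invariant family of such pairs, whose initial points are distributed with local mass $O(\lambda)$. The difference of the two resulting currents has $\Fill=O(\lambda\kappa)$.

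A vector field $Y$ defines the $1$-current $Y\mu$, which sends a form $\alpha$ to $\int\alpha(Y)\,d\mu$. Since the flows preserve $\mu$, the $\mu$-integral of the trajectories of a word $w$ is $\Sigma(w)^*\mu$. This is the usual flux of a volume preserving isotopy.

\head{Lemma 2.3.} {\it {\rm (a)} $\Fill(\xi^*\mu)=O(|\xi|)$ for $\xi\in\g$.

{\rm (b)} If $\bar w=1$, then $d(x,x\cdot w)=O(\eta)$, and $\int[x,x\cdot w]\,d\mu(x)\equiv0$ when $\eta$ is small. This holds uniformly in any smooth family of such words parametrized by a closed ball.}

\begin{proof}
Let $Y$ be a $\Gamma$-invariant divergence free field, so that $Y\mu$ is a cycle. Sweeping this cycle along the flows of a word $u$ gives
\begin{equation}\label{sweep}
\Fill\big((u_*Y-Y)\mu\big)=O(\sup|Y|).
\end{equation}
Average (\ref{sweep}) over the rotations $u\in SO(n)$. We find that $\Fill(Y\mu)=O(\sup|Y|)$ whenever the $SO(n)$-average of $Y$ is zero. As $n\ge3$, the group $SO(n)$ fixes no nonzero vector of $\g$ or of $\Lambda^2\R^n$. So this applies to $\xi^*$, which proves (a), and also to $Z(\xi,\zeta)$. By (\ref{Z}) and (\ref{sweep}), the fields in Lemma 2.1 therefore satisfy $Y_s\mu\equiv0$.

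If $\bar w=1$, then $w$ traces a loop in $G$. Retract this loop into $SO(n)$ using the polar decomposition. Subdivide the loops of the homotopy finely and take logarithms of successive ratios. We obtain a smooth family $w_s$ with $\bar w_s=1$, in which $w_1$ is a subdivision of $w$ and all letters of $w_0$ lie in $\mathfrak{so}(n)$. The word $w_0$ acts trivially, because $SO(n)$ acts on $X$. By Lemma 2.1, the path $s\mapsto x\cdot w_s$ from $x$ to $x\cdot w$ has length $O(\eta)$. The $\mu$-integral of these paths is $\int_0^1Y_s\mu\,ds\equiv0$. The strip estimate lets us replace them by the arcs $[x,x\cdot w]$. For a family over a ball, first deform along a radius to the word at the center.
\end{proof}

\section{Couplings with small flux}

In this section all measures and functions on powers of $X$ are invariant under the diagonal action of $\Gamma$, and densities are taken with respect to powers of $\mu$. A {\it coupling} is a measure on $X\times X$ both of whose marginals are $\mu$. The diagonal coupling is denoted by $\Delta$. If a coupling $K$ is carried by pairs at distance less than $r_0/2$, its {\it flux} is the current $J(K)=\int[x,y]\,dK(x,y)$.

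We call $K$ a {\it product} of $K_1,\dots,K_m$ if there is a measure on sequences $(y_0,\dots,y_m)$ under which $(y_{i-1},y_i)$ has distribution $K_i$ for each $i$, and $(y_0,y_m)$ has distribution $K$. The steps need not be independent. If a factor $K_i$ is itself a product, its factors may be substituted for it, by disintegrating the corresponding measure over the two endpoints.

Let $0<r\le r_0/100$. Let $P$ be the distribution of $(x,x\cdot\xi)$, where $x$ has distribution $\mu$ and $\xi$ is independent of $x$ and uniform in $B_r$. Put
$$\Lambda=\tfrac9{10}\Delta+\tfrac1{10}P.$$
So $\Lambda$ is the image of $\mu\times\nu$ for a symmetric probability measure $\nu$ on $B_r$. The couplings $P$ and $\Lambda$ are symmetric. In particular $J(\Lambda)=0$.

\head{Proposition 3.1.} {\it There is an integer $m=m(n)$, and for each $r$ there is $\theta=\theta(n,r)>0$, with the following property. Every coupling $D$ which is carried by pairs at distance at most $\theta$ and has $\Fill(J(D))\le\theta$ is a product of $m$ copies of $\Lambda$.}

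\medskip

For a function $\tau$ on $X^3$ we write $\partial\tau(a,b)=\int\tau(a,b,c)\,d\mu(c)$ and $\tau^-=\max(-\tau,0)$.

\head{Lemma 3.2.} {\it Let $R$ be a measure on $X\times X$ with density $k$, both of whose marginals are $\lambda\mu$, where $0\le\lambda\le1/2$. Let $\tau$ be a bounded alternating function, supported on triples of bounded diameter, with $\partial\tau(a,b)=k(a,b)-k(b,a)$. Suppose that the measure $Q$ with density $k+\partial(\tau^-)$ satisfies $Q\le P/10$. Then $R+(1-\lambda)\Delta$ is a product of three copies of $\Lambda$.}

\begin{proof}
Since $\tau^-(a,b,c)-\tau^-(b,a,c)=-\tau(a,b,c)$, the measure $Q$ is symmetric. Add up the following measures on $X^4$:
\begin{enumerate}
\item the sequences $(a,b,b,b)$, $(a,a,b,b)$, $(a,a,a,b)$, each weighted by $R/3$;
\item the sequences $(a,b,c,a)$, weighted by the density $\tau^-/3$;
\item the sequences $(a,b,a,a)$, $(a,b,b,a)$, $(a,a,b,a)$, each weighted by $\frac12(P/10-Q/3)$.
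\end{enumerate}
So far the distribution of $y_0$ is at most $(\lambda+\frac1{30}+\frac3{20})\mu\le\mu$. Add constant sequences to make it equal to $\mu$.

The function $\tau^-$ is cyclically invariant. So the off-diagonal part of each of the three steps is $Q/3+(P/10-Q/3)=P/10$. It follows by induction that each $y_i$ has distribution $\mu$ and each step has distribution $\Lambda$. Only sequences of the first kind have $y_0\ne y_3$. Thus $(y_0,y_3)$ has distribution $R+(1-\lambda)\Delta$.
\end{proof}

\begin{proof}[Proof of Proposition 3.1]
We first build a smoothing kernel. Put $\varrho=r/20$. Fix a smooth function $\phi:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1/2]$ and vanishes on $[1,\infty)$. Let $\chi(x,z)$ be $\phi(|\log_xz|/\varrho)$, normalized to have integral $1$ in $z$. Put
$$
\psi_a(x)=\psi(x,a)=\int\frac{\chi(x,z)\chi(a,z)}{\int\chi(x',z)\,d\mu(x')}\,d\mu(z).
$$
This function is smooth and symmetric. It vanishes for $d(x,a)\ge2\varrho$, and $\int\psi_a\,d\mu(a)=1$. So it is the density of a symmetric coupling $\Psi$.

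By the biLipschitz charts there is $A=A(n)\ge1$, independent of $r$, such that $\psi\le Ar^{-N}$ and such that $P$ has density at least $A^{-1}r^{-N}$ on pairs at distance less than $6\varrho$. Also $|d\psi_a|\le C_r$. Here and below $C_r$ denotes constants depending only on $n$ and $r$.

Let $\theta\le\varrho$, and let $D$ be as in the statement. Weight the sequences $(x,a,b,y)$ by $\psi_a(x)\psi_b(y)\,dD(x,y)$. This exhibits $D$ as a product of $\Psi,K,\Psi$, where $K$ is the coupling with density
$$k(a,b)=\int\psi_a(x)\psi_b(y)\,dD(x,y)\le Ar^{-N}.$$

Next we write the antisymmetric part of $k$ as a boundary, using a continuous version of Whitney forms. Choose $T$ with $\partial T=J(D)$ and $\|T\|\le2\theta$. Put
$$
\tau_1(a,b,c)=2\,T(\psi_c\,d\psi_a\wedge d\psi_b+\psi_a\,d\psi_b\wedge d\psi_c+\psi_b\,d\psi_c\wedge d\psi_a).
$$
As $\int d\psi_c\,d\mu(c)=0$, we have
$$\partial\tau_1(a,b)=2\,T(d\psi_a\wedge d\psi_b)=J(D)(\psi_a\,d\psi_b-\psi_b\,d\psi_a).$$
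For $d(x,y)\le\theta$ put
$$
z_{xy}(a,b)=\psi_a(x)\psi_b(y)-\psi_b(x)\psi_a(y)-\int_{[x,y]}(\psi_a\,d\psi_b-\psi_b\,d\psi_a).
$$
This function is antisymmetric, is bounded by $C_r\theta$, and has integral zero in each of $a$ and $b$. Put
$$
\tau_2(a,b,c)=\int\big(z_{xy}(a,b)\psi_c(x)+z_{xy}(b,c)\psi_a(x)+z_{xy}(c,a)\psi_b(x)\big)\,dD(x,y).
$$
Then $\partial\tau_2=\int z_{xy}\,dD$. So the alternating function $\tau=\tau_1+\tau_2$ satisfies
\begin{equation}\label{tau}
\partial\tau(a,b)=k(a,b)-k(b,a),\qquad|\tau|\le C_r\theta .
\end{equation}
Both $k$ and $\tau$ vanish unless their arguments are at mutual distance less than $6\varrho$. Choose $\theta$ so small that $\partial(\tau^-)\le Ar^{-N}$.

Fix an integer $q\ge20A^2$. The coupling $K$ is a product of $q$ copies of $K/q+(1-1/q)\Delta$: make the whole move at one of $q$ times, chosen uniformly. By Lemma 3.2, applied to $K/q$ and $\tau/q$, each of these is a product of three copies of $\Lambda$. The same argument, with $\tau=0$, applies to $\Psi$. So $D$ is a product of $9q$ copies of $\Lambda$.

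For use in Section 5 we append three more steps, whose product is $\Delta$. They are given by Lemma 3.2 with $R=0$ and $\tau=0$. We take $m=9q+3$.
\end{proof}

\section{Surfaces with small distortion}

Let $m$ be given by Proposition 3.1. Fix a closed hyperbolic surface $S_0$ of genus $1+m(n-1)$. Its fundamental group $\pi$ has generators $\alpha,\beta,\alpha_{ij},\beta_{ij}$, where $1\le i\le m$ and $1\le j\le n-1$, and the single relation
$$
\alpha c_1\cdots c_m=\beta\alpha\beta^{-1},\qquad c_i=\prod_{j}[\alpha_{ij},\beta_{ij}].
$$
The generators with first index $i$ form the {\it $i$-th block}. Let $\rho:\pi\to SO_0(2,1)\subset G$ be the holonomy of $S_0$. For each generator $s$ fix a word $w_s$ with $\bar w_s=\rho(s)$. We will deduce Theorem 1 from the following statement.

\head{Theorem 4.1.} {\it For every $\delta>0$, the following holds for all $\eta$ smaller than a constant depending only on $n$ and $\delta$. There are a finite index subgroup $\pi'<\pi$, a homomorphism $\varphi:\pi'\to\Gamma$ and a map $f:\pi\to X$ such that
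$$
f(\gamma'\gamma)=\varphi(\gamma')f(\gamma),\qquad d\big(f(\gamma s),f(\gamma)\cdot w_s\big)<\delta
$$
for all $\gamma'\in\pi'$, all $\gamma\in\pi$ and all generators $s$. The frame $f(1)$ may be taken within $\eta$ of any given frame.}

\medskip

We begin by deforming the handles.

\head{Lemma 4.2.} {\it There are $0<r\le r_0/(100m)$ and smooth maps $\zeta_s:B_r\to B_{\delta/2}$, one for each generator $s$ in a block, with the following property. Let $w_s(\xi)$ be $w_s$ followed by the letter $\zeta_s(\xi)$. Let $c_i(\xi)$ be the word obtained by substituting these words in $c_i$. Put $u_0=w_\alpha$ and $u_i=u_{i-1}c_i(0)$. Then
$$\bar u_m=\rho(\beta\alpha\beta^{-1}),\qquad
\bar u_{i-1}\,\overline{c_i(\xi)}\,\bar u_i^{-1}=\exp\xi\quad\text{for all }\xi\in B_r.$$}

\begin{proof}
We bend, as in \cite{JM}. Write $\R^{n,1}=W\oplus\langle e_3,\dots,e_n\rangle$ with $W=\R^{2,1}$. The hyperbolic element $\rho([\alpha_{ij},\beta_{ij}])$ fixes a unit vector $v_{ij}\in W$, and it fixes $e_3,\dots,e_n$. For $j\ge2$, conjugate $\rho(\alpha_{ij})$ and $\rho(\beta_{ij})$ by a small nontrivial rotation $k_{ij}$ of the plane $\langle v_{ij},e_{j+1}\rangle$. Put $k_{i1}=1$. This changes none of the commutators.

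Each new pair generates a group which acts absolutely irreducibly on $k_{ij}W$ and trivially on its orthogonal complement. An element of $\g$ commuting with the pair is thus scalar on $k_{ij}W$, and hence zero there. For fixed $i$ the spaces $k_{ij}W$ span $\R^{n,1}$. So each new block has discrete centralizer in $G$.

The product of commutators $G^{2(n-1)}\to G$ is a submersion at every tuple with discrete centralizer \cite[\S3.7]{Go}. The implicit function theorem now gives the maps $\zeta_s$.
\end{proof}

These choices do not involve $M$. Fix them, and let $\theta=\theta(n,r)$ be given by Proposition 3.1. From now on $\eta$ is small in terms of all these data.

\medskip

We now replace $X$ by a discrete set. Fix a finite Borel partition $\mathcal{E}$ of $B_r$ into sets of positive $\nu$-measure and diameter at most $\eta$. Fix a finite Borel partition $\mathcal{A}$ of $\Gamma\backslash X$ into sets of positive measure whose diameters are much smaller than both $\eta$ and the injectivity radius of $\Gamma\backslash X$. Two members of $\mathcal{A}$ are {\it neighbors} if their closures meet. The graph of neighbors is connected.

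List the members of $\mathcal{A}$ along a walk in this graph, dividing a set among its visits if it is visited more than once. Cut the list into a large number of consecutive parts of equal measure $\omega$, choose a point in each part, and lift to $X$. We obtain a $\Gamma$-invariant set $V\subset X$ with finitely many orbits, and an equivariant partition of $X$ into cells $X_p\ni p$, $p\in V$, of measure $\omega$ and diameter at most $\eta$. We may take $\omega$ as small as we wish, depending on $M$, $\eta$, $\mathcal{A}$ and $\mathcal{E}$.

Subsets of $V$ will be $\Gamma$-invariant. Bijections between them will be $\Gamma$-equivariant and will be written on the right. The {\it density} of $U\subset V$ is $\lambda=|\Gamma\backslash U|/|\Gamma\backslash V|$. We call $U$ {\it evenly spread} if some $\Gamma$-invariant measure on $U\times X$, carried by pairs at distance $O(\eta)$, has marginals $\omega\sum_{p\in U}\delta_p$ and $\lambda\mu$. In that case the first marginal has local mass $O(\lambda)$. The set $V$ itself is evenly spread.

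A bijection $\sigma:U\to U'$ {\it follows} the word $w$ if $d(p\sigma,p\cdot w)=O(\eta)$ for all $p\in U$. We then put
$$
J(\sigma,w)=\omega\sum_{p\in U}\big(\text{the trajectory of $p$ under $w$, followed by }[p\cdot w,p\sigma]\big).
$$
If $\sigma$ moves points by less than $r_0/2$, we put $J(\sigma)=\omega\sum_{p\in U}[p,p\sigma]$.

\head{Lemma 4.3.} {\it Let $U$ be evenly spread with density $\lambda$.

{\rm (a)} Every word is followed by some permutation of $U$. If $\sigma:U\to U'$ follows a word, then $U'$ is evenly spread.

{\rm (b)} If $\sigma:U\to U'$ follows $w$ and $\sigma':U'\to U''$ follows $w'$, then
$$J(\sigma\sigma',ww')\equiv J(\sigma,w)+J(\sigma',w'),\qquad J(\sigma^{-1},w^{-1})\equiv-J(\sigma,w).$$

{\rm (c)} If $\sigma:U\to U'$ follows $w$ and $\bar w=\bar w'$, then $\sigma$ follows $w'$ and
$$J(\sigma,w)-J(\sigma,w')\equiv\lambda\,(\Sigma(w)-\Sigma(w'))^*\mu.$$

In {\rm (b)} and {\rm (c)} the difference of the two sides has $\Fill=O(\lambda\eta)$.}

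\begin{proof}
(a) Pass from $p\in U$ to $x\in X$ by the given measure, then to $x\cdot w$, and then back to $U$ by the given measure. This defines a doubly stochastic matrix on $\Gamma\backslash U$. By Birkhoff's theorem its support contains a permutation. For one point $p$ in each orbit, choose a point of the target orbit which is reached from $p$ with positive probability, and extend equivariantly. The second assertion holds because a word acts by a Lipschitz map preserving $\mu$.

(b) Point by point, the two sides are paths with the same endpoints which stay within $O(\eta)$ of each other. Apply the strip estimate.

(c) The first assertion follows from Lemma 2.3(b). Let $l(x)$ be the loop which runs from $x$ along $w$, then along $[x\cdot w,x\cdot w']$, and then back along $w'$. By the strip estimate, the left side may be replaced by $\omega\sum_{p\in U}l(p)$, and then by
$$
\lambda\int l(x)\,d\mu(x)=\lambda(\Sigma(w)-\Sigma(w'))^*\mu+\lambda\int[y,y\cdot w^{-1}w']\,d\mu(y).
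$$
Apply Lemma 2.3(b) to the last term.
\end{proof}

Fix permutations $T$ and $A_0$ of $V$ which follow $w_\beta$ and $w_\alpha$. For each block, choose permutations of $V$ which follow the words $w_s(0)$ and substitute them in $c_i$. Let $A_i$ be $A_{i-1}$ followed by the result. Then $A_i$ follows $u_i$, and Lemma 4.3(b) gives
\begin{equation}\label{A}
J(A_i,u_i)\equiv J(A_0,u_0).
\end{equation}

Let $\mathcal{D}$ be the set of permutations $D$ of $V$ which move each point by at most $\theta/2$ and have $\Fill(J(D))\le\theta/2$. This set is finite and contains the identity. The next lemma is the main step.

\head{Lemma 4.4.} {\it If $\eta$ is small enough in terms of $n$ and $\delta$, and $\omega$ is small enough, the following holds. For every $D\in\mathcal{D}$ there are $D^+\in\mathcal{D}$ and permutations $\sigma_s$ of $V$, one for each generator $s$ in a block, such that $d(p\sigma_s,p\cdot w_s)<\delta$ for all $p$ and
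\begin{equation}\label{rel}
DA_0\,C_1\cdots C_m=T\,D^+A_0\,T^{-1}.
\end{equation}
Here $C_i$ is obtained by substituting the $\sigma_s$ in $c_i$.}

\begin{proof}
No implied constant below depends on $D$.

\smallskip
{\it Step 1: a path for each point.} Consider the coupling
$$\widehat D=\omega^{-1}\sum_{p\in V}\mu|_{X_{pD}}\times\mu|_{X_p}.$$
For $y\in X_{pD}$ and $y'\in X_p$, the strip estimate applies to the quadrilateral $p,pD,y,y'$. After integration its sides $[pD,y]$ and $[y',p]$ cancel, because $D$ is a permutation. So $J(\widehat D)\equiv-J(D)$.

For small $\eta$, Proposition 3.1 therefore applies to $\widehat D$. It gives a measure $\Pi$ on sequences $y=(y_0,\dots,y_m)$, with $y_i=y_{i-1}\cdot\xi_i$, under which $(y_{i-1},\xi_i)$ has distribution $\mu\times\nu$. Let $l(y)$ be the closed polygon with vertices $y_0,\dots,y_m$. Then
\begin{equation}\label{loops}
\int l(y)\,d\Pi=mJ(\Lambda)-J(\widehat D)\equiv J(D).
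\end{equation}

For one point $p$ in each orbit, independently choose a sequence $y(p)$ according to $\Pi$ conditioned on $y_m\in X_p$. Extend this choice equivariantly. Then $y_0(p)\in X_{pD}$, and the random measure $\Pi'=\omega\sum_p\delta_{y(p)}$ has expectation $\Pi$.

The {\it type} of a sequence records the members of $\mathcal{A}$ containing the projections of the $y_i$ and the members of $\mathcal{E}$ containing the $\xi_i$. The number of types is finite and independent of $\omega$. Modulo $\Gamma$, the $\Pi'$-mass of each type has variance at most $\omega\,\mu(\Gamma\backslash X)$. By Chebyshev's inequality we can fix the sequences so that $\Pi'$ and $\Pi$ give each type the same mass, up to an error which tends to zero with $\omega$, uniformly in $D$.

For small $\omega$ this has two consequences. First, for $E\in\mathcal{E}$ let $U_{i,E}=\{p:\xi_i(p)\in E\}$, and let $\lambda_{i,E}$ be its density. We have $\sum_E|\lambda_{i,E}-\nu(E)|\le\eta$, and
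\begin{equation}\label{spread}
\omega\sum_{p\in U_{i,E}}\delta_{y_{i-1}(p)}\ \text{ can be transported to $\lambda_{i,E}\mu$ within distance $O(\eta)$.}
\end{equation}
Indeed, on $\Gamma\backslash X$ these measures have the same total mass, and almost the same positive mass on each member of $\mathcal{A}$. We correct the discrepancy by moving mass between neighbors along a spanning tree. Each member holds much more than it has to pass on, so no mass moves twice. We then redistribute the mass within each member.

Second,
\begin{equation}\label{loops2}
\omega\sum_pl(y(p))\equiv J(D).
\end{equation}
To see this, match $\Pi'$ with $\Pi$ within each type, so that matched sequences are $O(\eta)$ apart. For small $\omega$ the unmatched part has local mass at most $\eta$. Each $l(y)$ lies in one chart, and so it bounds area $O(1)$. Now (\ref{loops2}) follows from (\ref{loops}) and the strip estimate.

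\smallskip
{\it Step 2: the permutations.} We treat the blocks in order. Write
$$H_i=A_{i-1}C_iA_i^{-1},\qquad p_0=pD,\qquad p_i=p_{i-1}H_i.$$
We will arrange that
\begin{equation}\label{track}
d(p_i,y_i(p))=O(\eta).
\end{equation}
This holds for $i=0$. Assume it for $i-1$. The sets $W_E=\{p_{i-1}:p\in U_{i,E}\}$ partition $V$, and they are evenly spread by (\ref{spread}). The same is then true of the sets $W_EA_{i-1}$.

Choose $\xi_E\in E$. For each generator $s$ of the $i$-th block, let $\sigma_s$ permute each $W_EA_{i-1}$ and follow $w_s(\xi_E)$ there. This is possible by Lemma 4.3(a), and it gives $d(p\sigma_s,p\cdot w_s)\le\delta/2+O(\eta)<\delta$. On $W_E$ the map $H_i$ follows the word
$$v_E=u_{i-1}c_i(\xi_E)u_i^{-1}.$$
Since $\bar v_E=\exp\xi_E$, it also follows the one-letter word $\xi_E$. This proves (\ref{track}) for $i$. There are only $m$ blocks, so the constants stay bounded.

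\smallskip
{\it Step 3: the flux of $H_i$.} We have $\Sigma(v_E)=0$. By Lemma 4.3(c) and the strip estimate,
$$J(H_i|_{W_E})\equiv J(H_i|_{W_E},v_E)+\lambda_{i,E}\,\xi_E^*\mu .$$
The errors are $O(\lambda_{i,E}\eta)$, so we may sum over $E$. As $\nu$ has mean zero, $\sum_E\lambda_{i,E}\xi_E=O(\eta)$. By Lemma 2.3(a), the sum of the last terms is $\equiv0$.

Expand the remaining terms by Lemma 4.3(b). Each $\sigma_s$ permutes $W_EA_{i-1}$ and occurs in $C_i$ once with each sign, so its contributions cancel. Using (\ref{A}), we obtain
\begin{equation}\label{H}
J(H_i)\equiv J(A_{i-1},u_{i-1})-J(A_i,u_i)\equiv0 .
\end{equation}

\smallskip
{\it Step 4: the new defect.} The permutation $D'=DH_1\cdots H_m$ sends $p$ to $p_m$. By (\ref{track}) it moves points by $O(\eta)$, since $y_m(p)\in X_p$. The closed polygon $p,p_0,\dots,p_m$ stays within $O(\eta)$ of $l(y(p))$. Summing over $p$ and using (\ref{loops2}), we find
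$$J(D)+\sum_iJ(H_i)-J(D')\equiv J(D).$$
By (\ref{H}) this says that $J(D')\equiv0$.

Put $D^+=T^{-1}D'A_mTA_0^{-1}$, so that (\ref{rel}) holds. This permutation follows the word $v=w_\beta^{-1}u_mw_\beta u_0^{-1}$. By Lemma 4.3(b) and (\ref{A}) we have $J(D^+,v)\equiv0$. Since $\bar v=1$ and $\Sigma(v)=0$, Lemma 4.3(c) shows that $D^+$ moves points by $O(\eta)$ and that $\Fill(J(D^+))=O(\eta)$. The implied constants are independent of $M$ and $D$. So $D^+\in\mathcal{D}$ for small $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem 4.1]
Fix one choice in Lemma 4.4 for each $D$. Since $\mathcal{D}$ is finite and nonempty, the map $D\mapsto D^+$ has a periodic orbit $D_k$, $k\in\mathbb{Z}/h$. Let $\sigma_{s,k}$ be the permutations chosen for $D_k$. On $V\times\mathbb{Z}/h$ put
$$
(p,k)\alpha=(pD_kA_0,k),\qquad(p,k)\beta=(pT,k+1),\qquad(p,k)s=(p\sigma_{s,k},k),
$$
where $s$ is a generator in a block. By (\ref{rel}) this defines a right action of $\pi$. It commutes with the action of $\Gamma$, which is free and has finitely many orbits.

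Choose any $z=(p,0)$. The stabilizer $\pi'$ of the orbit $\Gamma z$ has finite index in $\pi$, and the equation $z\gamma=\varphi(\gamma)z$ defines a homomorphism $\varphi:\pi'\to\Gamma$. Let $f(\gamma)$ be the first coordinate of $z\gamma$. This map has the required properties, and $f(1)=p$ is an arbitrary point of $V$.
\end{proof}

It remains to pass from approximate orbits to lengths.

\begin{proof}[Proof of Theorem 1]
Suppose first that $S=S_0$. Let $o\in\H^2\subset\H^n$ be the point fixed by $SO(n)$, and let $d_0$ be the diameter of $S_0$. Fix a large number $L$, and put $R=4L+2d_0$. Apply Theorem 4.1, and write $z_\gamma=\rho(\gamma)o$ and $q_\gamma=\pr f(\gamma)$.

There are finitely many $\gamma'\in\pi$ with $d(o,z_{\gamma'})\le R$. For each of them write $\rho(\gamma')=\exp(v)k$, with $v\in\R^2$ and $k\in SO(2)$, so that $|v|=d(o,z_{\gamma'})$. Express $\gamma'$ in the generators, and use Theorem 4.1 and Lemma 2.3(b). If $\delta$ and $\eta$ are small in terms of $R$ and $n$, we get
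\begin{equation}\label{local}
d\big(q_{\gamma\gamma'},\pr(f(\gamma)\cdot v)\big)\le1\qquad\text{for all }\gamma\in\pi.
\end{equation}
Geodesics in $\widetilde M$ are minimizing. So the map $z_\gamma\mapsto q_\gamma$ changes distances of size at most $R$ by at most $1$.

Now let $d(o,z_\gamma)\ge L$. Cut the segment from $o$ to $z_\gamma$ into $k$ pieces with lengths in $[L,2L]$. Choose an orbit point within $d_0$ of each division point, keeping the two ends. Let $x_0,\dots,x_k$ be the corresponding points of $\widetilde M$. Each $d(x_{j-1},x_j)$ is within $2d_0+1$ of the length of the $j$-th piece. The Gromov products satisfy $(x_{j-1}|x_{j+1})_{x_j}\le c$, where $c=3d_0+2$.

The space $\widetilde M$ is $\mathrm{CAT}(-1)$, so it is $\delta_0$-hyperbolic for an absolute constant $\delta_0$. For large $L$ all the steps are longer than $2(c+\delta_0)$. The four point inequality then gives, by induction on $j$,
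\begin{equation}\label{gromov}
(x_0|x_{j+1})_{x_j}\le c+\delta_0 .
\end{equation}
Hence $d(x_0,x_k)\ge\sum_jd(x_{j-1},x_j)-2k(c+\delta_0)$. It follows that
$$
\big|d(q_1,q_\gamma)-d(o,z_\gamma)\big|\le\frac CL\,d(o,z_\gamma),
$$
where $C$ depends only on $S_0$.

Thus $\varphi$ is a quasi-isometric embedding, and its image is quasiconvex. Applying the last inequality to high powers of $\gamma\in\pi'$ gives
$$|\ell_M(\varphi(\gamma))-\ell_{S_0}(\gamma)|\le\frac CL\,\ell_{S_0}(\gamma).$$
The homomorphism $\varphi$ is induced by a map from the cover $\pi'\backslash\H^2$ to $M$. For large $L$ this map has distortion at most $\sqrt{1+\epsilon}$. The numbers $L$, $\delta$ and $\eta$ depend only on $n$ and $\epsilon$.

Now let $S$ be arbitrary. By \cite{KM2}, any two closed hyperbolic surfaces have finite covers related by a $K$-quasiconformal homeomorphism, for every $K>1$. By Wolpert's inequality such a homeomorphism changes lengths of closed geodesics by a factor of at most $K$. Apply this to $S$ and $S_0$ with $K=\sqrt{1+\epsilon}$. Intersect the resulting subgroup of $\pi$ with $\pi'$, and compose the two maps.
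\end{proof}

\section{Limit circles and homology classes}

Passing to a finite cover does not change the limit set, and it multiplies the homology class by a positive integer. So it is enough to prove Theorem 2 for $S=S_0$.

\begin{proof}[Proof of Theorem 2{\rm (a)}]
Take $f(1)$ within $\eta$ of a frame at $q$ whose first two vectors span the given plane. Use this frame to identify the plane with $\R^2$. For a unit vector $e\in\R^2$, apply the construction above to the ray from $o$ in the direction $e$. The points $x_j$ converge to a limit point of $\varphi(\pi')$, and every limit point arises in this way.

Applying (\ref{gromov}) to the reversed sequences gives $(x_0|x_k)_{x_1}\le c+\delta_0$ for all $k$. So the ray from $q$ to the limit point passes within a distance of $x_1$ which is bounded independently of $L$. By (\ref{local}), for small $\eta$ the point $x_1$ is within $2$ of $\exp_q(v)$ for some $v\in\R^2$. Here $|v|\ge L-d_0$, and $v$ makes an angle $O(e^{-L})$ with $e$. By the $\mathrm{CAT}(-1)$ inequality, the ray also makes an angle $O(e^{-L})$ with $e$. It remains to take $L$ large.
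\end{proof}

For part (b) it suffices to show that each nonzero class in $H^2(M;\R)$ is nonzero on one of our surfaces. The pullback of the class to $\Gamma\backslash X$ is nonzero, because $H^1(SO(n);\R)=0$. For a $\Gamma$-invariant $2$-form $\Omega$ on $X$ put
$$\|\Omega\|_*=\int_{\Gamma\backslash X}\ \sup_{d(x,x')\le1}|\Omega(x')|\ d\mu(x).$$
Replacing the radius $1$ by another fixed radius changes this norm by a bounded factor. The norm dominates the $L^1$ norm, so its infimum over our class is positive. Choose a representative $\Omega$ whose norm is at most twice the infimum.

Since $\widetilde M$ is contractible, $\Omega=d\Theta$ for a $1$-form $\Theta$ on $X$, which is not $\Gamma$-invariant. For a loop $l$ in $X$ write $\Omega(l)=\int_l\Theta$. Let $\Omega(a,b,c)$ be the value on the triangle with vertices $a,b,c$. Let $\mathcal{T}$ be the set of triples at mutual distance less than $6\varrho$.

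\head{Lemma 5.1.} {\it There is a $\Gamma$-invariant alternating function $\tau_0$, supported in $\mathcal{T}$, such that $|\tau_0|\le1$, $\partial\tau_0=0$ and
$$\int_{\Gamma\backslash\mathcal{T}}\Omega(a,b,c)\,\tau_0(a,b,c)\,d\mu^3\ge C_r^{-1}\|\Omega\|_*.$$}

\begin{proof}
For an antisymmetric function $g$ put $\delta g(a,b,c)=g(a,b)+g(b,c)+g(c,a)$. Then $\Omega(a,b,c)=\delta g_0(a,b,c)$, where $g_0(a,b)=\int_{[a,b]}\Theta$. By the Hahn--Banach theorem, it is enough to show that $\delta g$ has norm at least $C_r^{-1}\|\Omega\|_*$ in $L^1(\Gamma\backslash\mathcal{T})$ whenever $g-g_0$ is bounded, antisymmetric and $\Gamma$-invariant.

Put $\Theta'=\iint g(a,b)\,\psi_a\,d\psi_b\;d\mu(a)\,d\mu(b)$. Then
$$d\Theta'=\iiint\delta g(a,b,c)\,\psi_c\,d\psi_a\wedge d\psi_b\;d\mu^3 .$$
So $d\Theta'$ is $\Gamma$-invariant and $\|d\Theta'\|_*\le C_r\|\delta g\|_{L^1}$.

We claim that $d\Theta'$ is cohomologous to $\Omega$ on $\Gamma\backslash X$. Put $u(x)=\int\psi_a(x)g_0(x,a)\,d\mu(a)$. When $g=g_0$, the form $\Theta'-\Theta-du$ depends linearly and $\Gamma$-equivariantly on $\Theta$, and direct substitution shows that it vanishes if $\Theta$ is exact. Each $\gamma^*\Theta-\Theta$ is exact, since $H^1(X;\R)=0$. Therefore $\Theta'-\Theta-du$ is $\Gamma$-invariant. This remains true when an invariant function is added to $g_0$, which proves the claim. By the choice of $\Omega$, we conclude that $\|d\Theta'\|_*\ge\|\Omega\|_*/2$.
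\end{proof}

\begin{proof}[Proof of Theorem 2{\rm (b)}]
All sums and integrals here are taken modulo $\Gamma$. We run the construction of Section 4 twice. For the last three steps in Proposition 3.1, we use Lemma 3.2 with $R=0$ and $\tau=\pm\kappa\tau_0$, with one sign in each run. Here $\kappa=\kappa(n,r)>0$ is small enough for that lemma to apply.

In either run, the polygon $l(y)$ consists of the quadrilateral $(x,a,b,y)$ from the proof of Proposition 3.1, with some triangles and doubled arcs attached. The quadrilaterals contribute at most $C_r\theta\|\Omega\|_*$ to $\int\Omega(l(y))\,d\Pi$. Indeed, up to such an error we may replace the last vertex by $x$, both in the polygon and in the weight, and the integral then vanishes by antisymmetry in $a$ and $b$. By (\ref{tau}), the triangles from the first $9q$ steps contribute at most a similar amount. So Lemma 5.1 gives
\begin{equation}\label{shift}
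\Big|\int\Omega(l(y))\,d\Pi\pm I\Big|\le C_r\theta\|\Omega\|_*,\qquad
I=\frac\kappa6\int\Omega\,\tau_0\ge C_r^{-1}\|\Omega\|_* .
\end{equation}

The action of $\pi$ on $(\Gamma\backslash V)\times\mathbb{Z}/h$ defines a possibly disconnected cover of $S_0$. Each of its components maps to $M$ as in Theorem 1. Represent its edges by the paths in $X$ used in Lemma 4.4; the $\alpha$-edge at $p$ is $[p,pD]$ followed by the path of $A_0$. Our cohomology class takes the value $\sum\Omega(\partial e)$ on the cover, where $e$ runs over the $2$-cells.

Consider the $2$-cell based at $(p,k)$, with the notation of Lemma 4.4 for $D=D_k$. Insert the paths of the $A_i$, traversed in both directions, into its boundary. The boundary then splits into $m+2$ loops. Up to a displacement of size $O(\eta)$, these are
\begin{enumerate}
\item the polygon $l(y(p))$;
\item for each $i$, the trajectory of $y_{i-1}(p)$ under $u_{i-1}c_i(\xi_i)u_i^{-1}(-\xi_i)$, closed by a short arc;
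\item the trajectory of $y_m(p)$ under $u_mw_\beta w_\alpha^{-1}w_\beta^{-1}$, closed by a short arc.
\end{enumerate}
Sum over $p$ with weight $\omega$, and replace $\Pi'$ by $\Pi$ as in the proof of (\ref{loops2}). For small $\omega$ the total error is $O(\eta)\|\Omega\|_*$. The loops of the second and third kinds contribute a number $I_0$ which is the same for every $k$ and in both runs, because $(y_{i-1},\xi_i)$ and $y_m$ always have distributions $\mu\times\nu$ and $\mu$.

By (\ref{shift}), the values of our class on the two covers, each multiplied by the corresponding $\omega/h$, are $I_0-I$ and $I_0+I$, up to errors of size $(C_r\theta+O(\eta))\|\Omega\|_*$. Decrease $\theta$, and then $\eta$, in terms of $n$ and $\epsilon$ only, so that these errors are less than $I$. Then the two values are different. So the class is nonzero on some component of one of the two covers.
\end{proof}

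\end{document}
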